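# A SEMI-STABLE MODEL OF THE SIEGEL VARIETY OF GENUS $g$ WITH LEVEL STRUCTURES OF SIMPLE SUPERCUSPIDAL TYPE

Claude

*Autonomous unpublished manuscript*

## 0. — Introduction

Let $\mathcal H_g$ be the Siegel half-space, $N\ge 3$ an integer and $p\nmid N$ a prime. Let $I_1\subset \mathrm{Sp}(2g,\mathbb Z_p)$ be the group of matrices that are unipotent upper triangular modulo $p$, the symplectic form being antidiagonal. For $c_0,\dots,c_g\in\mathbb F_p^\times$ put
$$\chi(\gamma)=c_0\,p^{-1}\gamma_{2g,1}+c_1\gamma_{1,2}+\dots+c_g\gamma_{g,g+1}\pmod p .$$
These are the affine generic characters of $I_1$, from which Gross and Reeder [GR] construct the simple supercuspidal representations, of depth $1/2g$. We study the reduction at $p$ of the Siegel variety $S_\chi$ with complex components $\mathcal H_g/(\Gamma(N)\cap\ker\chi)$.

Let $S$ be the usual integral model of level $\Gamma_0(p)\cap\Gamma(N)$. Semi-stable resolutions of $S$ were found by de Jong for $g=2$ and by Genestier [G1] for $g=3$; see also Faltings [F]. The construction proposed for all $g$ in [G2] rests on compactifications of Lafforgue that later proved not to be toroidal in general. Maximal parahoric levels are treated in [YZZ], and other levels of depth zero in [Y] and [T1]. At positive depth, the literature I know provides semi-stable models for curves [We], but only individual affinoids in higher rank ([IT], [T2]). Here we obtain a whole model at positive depth, in every genus.

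Put $d=g(g+1)/2$ and
$$r_g=2^g\,(p+1)^{\lceil g/2\rceil}(p-1)^{\lfloor g/2\rfloor}.$$
Let $S_\tau\subset S(\overline{\mathbb F}_p)$ be the zero-dimensional Kottwitz–Rapoport stratum.

**THEOREM.** — *Suppose $p>2g+1$. Over a finite extension $O$ of $W(\overline{\mathbb F}_p)$, the variety $S_\chi$ has a strictly semi-stable model that is projective over $S_O$. Above each point of $S_\tau$, its special fibre contains $r_g$ disjoint open copies of the variety*
$$Y^p-Y=Z_1^2+\dots+Z_d^2 .$$

These varieties account for the whole $\chi$-part of the nearby cycles (Theorem 4.4.1).

Here is the idea of the construction. The variety $S_\chi$ is obtained from the variety of level $I_1$ by extracting, locally, a $p$-th root of a unit $q$. As in [G1], we blow up Schubert cells in order of dimension. We do so with weights that depend on $p$, chosen to make $d\log q$ homogeneous transversally to each cell. A Kodaira–Spencer formula then shows that the leading term of $d\log q$ has no zero outside the interior of the first exceptional divisor.

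On that interior, the leading term is the differential of a Morse function on an open subset of the Lagrangian Grassmannian. This function is a form of Rietsch's mirror potential [Ri], which also defines Kloosterman sheaves ([HNY], [LT]). Each critical point produces one Artin–Schreier variety, of the kind found by Imai and Tsushima [IT] in the Lubin–Tate tower.

Section 2 contains the weighted resolution and the statement about $d\log q$, which is proved in Section 3. Section 4 deduces the theorem. The argument does not reach the primes $p\le 2g+1$, the levels $\Gamma(p^n)$, or the cusps.

## 1. — Review of the level structures and of the local model

**1.1.** — Throughout, $p>2g+1$, $n=2g$, $\mathbb F=\overline{\mathbb F}_p$, $W=W(\mathbb F)$, and $\zeta$ is a primitive $p$-th root of unity.

The $W$-scheme $S$ classifies chains $A_0\to\dots\to A_g$ of isogenies of degree $p$, with compatible principal polarizations at both ends and a level $N$ structure ([dJ], [G1]). Extend the chain to $(A_i)_{i\in\mathbb Z}$ by $A_{-i}=A_i^\vee$ and $A_{i+n}=A_i$, so that $n$ consecutive isogenies compose to $p$. Put $G_j=\ker(A_{j-1}\to A_j)$. Its Cartier dual is $G_{1-j}$.

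Over $W[\zeta,1/p]$, let $S_1\to S$ classify periodic systems of generators $P_j\in G_j$ with $\langle P_j,P_{1-j}\rangle=\zeta$ for $1\le j\le g$. The fibre of $A_{j-1}\to A_j$ over $P_{j+1}$ is a $G_j$-torsor. Pushing it out by $P_{1-j}:G_j\to\mu_p$ gives a $\mu_p$-torsor $Q_j$. We define $S_\chi\to S_1$ to be the torsor $\prod_{j=0}^gQ_j^{c_j}$. The group $I_1$ acts on $Q_j$ through its $j$-th simple root coordinate, so up to the signs of the $c_j$ this is the variety of the introduction.

The $P_j$, and hence the $Q_j$, extend to every normal $W[\zeta]$-flat scheme over $S$ whose generic fibre maps to $S_1$. On such a scheme, $Q_j$ is locally the Kummer torsor of a unit $q_j$. We put $q=\prod_{j=0}^g q_j^{c_j}$.

**1.2.** — Let $R$ be a $W[x]$-algebra. Give $R[t^{\pm1}]^n$ an $R$-basis $(e_i)_{i\in\mathbb Z}$ with $te_i=e_{i-n}$, and let $\Lambda_i$ be the span of the $e_j$ with $j\le i$. We use an alternating form that is antidiagonal, with entries $\pm1$, in the basis $e_{1-n},\dots,e_0$. Then $\Lambda_{-i}$ is dual to $\Lambda_i$. The module $V_i=\Lambda_i/(t-x)\Lambda_i$ has basis $e_{i-n+1},\dots,e_i$.

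Let $M(R)$ be the set of chains of $R[t]$-modules $\Omega_i\subset\Omega_{i+1}$ such that

- $(t-x)\Lambda_i\subset\Omega_i\subset\Lambda_i$ and $t\Omega_i=\Omega_{i-n}$;
- the image $\omega_i\subset V_i$ of $\Omega_i$ is locally a direct summand of rank $g$, and $\omega_{-i}=\omega_i^\perp$.

The scheme $M$ is projective over $W[x]$. Where $x$ is invertible it is the Lagrangian Grassmannian. Its fibre at $x=p$ is the local model of $S$.

The automorphism group $\mathcal I$ of the polarized chain $(V_i)$ acts on $M$. It is smooth over $W[x]$ with connected fibres, and the product of its diagonal torus $T$ and its root subgroups is a fibrewise dense open subscheme (see [PZ]).

**1.3.** — We write $t$-linear maps as periodic matrices: $\alpha e_j=\sum_i\alpha_{ij}e_i$, with $\alpha_{i+n,j+n}=\alpha_{ij}$. Let $U$ be the group of upper unitriangular symplectic matrices over $R[t]$. Let $U^-$ be the group of lower unitriangular similitudes over $R[[t^{-1}]]$.

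Let $\mathfrak W$ be the finite set of bijections $w$ of $\mathbb Z$ satisfying
$$w(i+n)=w(i)+n,\qquad i-n\le w(i)\le i,\qquad w(i)+w(1-i)=1-n .$$
Lift $w$ to a similitude $\dot w:e_j\mapsto\pm e_{w(j)}$ with multiplier $t$. The group $U_w=U\cap\dot wU^-\dot w^{-1}$ is a finite product of root groups. We have the usual unique decompositions
$$U=U_w\cdot(U\cap\dot wU\dot w^{-1}),\qquad \dot wU^-\dot w^{-1}=U_w\cdot(U^-\cap\dot wU^-\dot w^{-1}).\tag{1}$$

The fibre of $M$ at $x=0$ lies in the affine flag variety and is the union of the Schubert cells $C_w=U_w\dot w\Lambda_\bullet$, for $w\in\mathfrak W$. Fix a total order on $\mathfrak W$ refining the order by $\dim C_w$. Then $C_w$ is closed in the open set $M^{\ge w}=M\setminus\bigcup_{w'<w}C_{w'}$.

Call $j$ a *descent* of $w$ if $w^{-1}(j)>w^{-1}(j+1)$, and an *ascent* otherwise. The entry $u_{j,j+1}$ vanishes on $U_w$ if $j$ is an ascent, and on $U\cap\dot wU\dot w^{-1}$ if $j$ is a descent. The smallest element of $\mathfrak W$ is $\tau:i\mapsto i-g$. Every other element has a descent in $[0,g]$.

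Let $M_w\subset M$ be the standard affine chart on which, for all $i$, $\Omega_i$ is complementary to the span of the $e_{w(j)}$ with $j>i$. On $M_w$ there is a unique matrix $\alpha$ such that $\Omega_\bullet=\alpha\Lambda_\bullet$ and $\dot w^{-1}\alpha$ is lower unitriangular. We identify a point of $M_w$ with $(\alpha,x)$.

Both $\alpha$ and $\beta=(t-x)\alpha^{-1}$ are upper triangular and polynomial in $t$. The adjoint of $\beta$ satisfies the conditions defining $\alpha$, so $\alpha$ is a similitude with multiplier $t-x$. By (1),
$$M_w=U_w\times\Sigma_w,\qquad\text{where }\Sigma_w=\{\alpha\in U^-\dot w\}.$$
The *vertex* of $\Sigma_w$ is the section $\alpha=\dot w$, $x=0$.

For an upper triangular matrix $\alpha$ we put
$$a_j(\alpha)=\alpha_{jj},\qquad \varphi_j(\alpha)=\alpha_{j,j+1}/\alpha_{j+1,j+1}.$$
On $M_w$ we have $a_j(\alpha)\beta_{jj}=-x$.

**1.4.** — The trivializations $H_1^{\rm dR}(A_\bullet)\simeq V_\bullet$ form an $\mathcal I$-torsor over $S$. Each one defines a map to $M|_{x=p}$, with $\omega_i=\omega_{A_i^\vee}$ and $V_i/\omega_i=\mathrm{Lie}\,A_i$. The set $S_\tau$ is the preimage of $C_\tau$.

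Étale locally near a point $o\in S(\mathbb F)$, there is a trivialization that is horizontal to first order at $o$, and the resulting map to $M|_{x=p}$ is étale ([dJ, §4], [RZ, 3.33]). We always use such a trivialization. The Gauss–Manin connection is then $d+\Gamma$, where $\Gamma$ is an upper triangular periodic matrix of 1-forms *vanishing at $o$*.

By [OT], near $o$ the groups $G_j$ and $G_{1-j}$ have dual coordinates. Let $y_j$ be the coordinate of $P_j$, and let $\pi=\zeta-1$. Up to units of the strict local ring of $S_{W[\zeta]}$ at $o$,
$$y_j^{p-1}=a_j(\alpha),\qquad y_jy_{1-j}=\pi .\tag{2}$$
For the first relation, note that the Oort–Tate parameter generates the Fitting ideal of $\omega_{G_j}$. This is also the Fitting ideal of
$$\mathrm{coker}(\mathrm{Lie}\,A_{j-1}\to \mathrm{Lie}\,A_j)=\Lambda_j/(\Lambda_{j-1}+\Omega_j),$$
namely $(a_j(\alpha))$. Finally, the Hodge–Tate image $P_j^*(dT/T)\in\omega_{G_j^\vee}$ is $y_j$ times a generator defined on $S$.

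## 2. — A weighted resolution of the local model

**2.1.** — Let $\mathcal F^\bullet$ be a multiplicative filtration by ideals on a scheme $X$. Assume that $\mathcal F^i=\mathcal O_X$ for $i\le0$ and that the Rees algebra is finitely generated. Following [Wł], let $\mathrm{Rees}(X,\mathcal F)$ be the complement, in $\mathrm{Spec}\bigoplus_{i\in\mathbb Z}\mathcal F^is^{-i}$, of the common zeros of the $\mathcal F^is^{-i}$ with $i>0$.

The group $\mathbb G_m$ acts on this scheme with finite stabilizers, and the quotient is $\mathrm{Proj}\bigoplus_{i\geq 0}\mathcal F^i$. The locus $s\neq0$ is $(X\setminus V(\mathcal F^1))\times\mathbb G_m$. The construction commutes with flat base change.

Let $O$ be the ring of integers of a finite extension of $W[\zeta,1/p]$. A *torus model* of $S_1$ (or of $S_\chi$) is an $O$-flat scheme $X$ of finite type over $S_O$, with an action of a split torus $\mathbb T$, such that

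- $[X/\mathbb T]$ has finite inertia, and its coarse space $X/\mathbb T$ is projective over $S_O$;
- the generic fibre of $X$ is a $\mathbb T$-torsor over $S_1$ (or over $S_\chi$).

The map $X\to X/\mathbb T$ is then affine. Torus models are preserved by extension of $O$ and by normalization. They are also preserved by invariant blow-ups and Rees constructions centred in the special fibre.

Log structures are always those defined by the special fibre. We shall use the following theorem ([KKMS, Ch. III], [Sa, §1]; for strictness, begin with a barycentric subdivision).

> **(SS)** A quasi-compact log smooth $O$-scheme has, after a finite extension of $O$ and normalization, a log blow-up that is strictly semi-stable.

A log blow-up is $\mathbb T$-equivariant, because $\mathbb T$ is smooth and connected. It is an isomorphism over the smooth locus.

**2.2.** — Choose an integer $m>0$ divisible by $2p$, and put $\delta=nm$. For $w\in\mathfrak W$ set
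$$\epsilon_w(j)=m\sum_{k\ge1}p^{-k}\big(w^{-k}(j)-w^{1-k}(j)\big),$$
$$\lambda_w(j)=mj+p\,\epsilon_w(j),\qquad \nu_w(j)=mj+\epsilon_w(j).$$
The series have periodic coefficients, so we may take $m$ divisible enough for all $\epsilon_w(j)$ to be integers. The definitions give
$$0\le\epsilon_w(j)\le\frac{\delta}{p-1}<m,\qquad \epsilon_w(j)+\epsilon_w(1-j)=\frac\delta{p-1},\qquad\lambda_w(w(j))=\nu_w(j).\tag{3}$$
The strict inequality is the hypothesis $p>2g+1$. It shows that $\nu_w$ is strictly increasing. Hence the integer
$$\partial\lambda_w(j)=\lambda_w(j+1)-\lambda_w(j)$$
is *negative if $j$ is a descent of $w$ and positive if $j$ is an ascent*. It is divisible by $p$.

The rescaling $e_i\mapsto s^{\lambda_w(i)}e_i$ defines an action $*$ of $\mathbb G_m$ on $M$. It preserves the cells and multiplies $x$ by $s^\delta$. On $M_w$ it is given by
$$(s*\alpha)_{ij}=s^{\lambda_w(i)-\nu_w(j)}\alpha_{ij}.$$
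The non-constant entries of $\alpha$ are among the $\alpha_{w(k),j}$ with $k>j$, and these have positive weight. So $\Sigma_w$ is a cone contracted to its vertex. In particular, the complement $\Sigma_w^*$ of the vertex meets only cells $C_{w'}$ with $w'>w$.

Let $\mathcal F_w^i$ be the ideal on $M_w=U_w\times\Sigma_w$ generated by the functions of weight $\ge i$ on $\Sigma_w$. Extend it by the unit ideal to $M^{\ge w}$. Over $M_w$, its Rees construction is
$$U_w\times\Sigma_w^*\times\mathbb A^1\longrightarrow M_w,\qquad(u,\sigma,s)\longmapsto u\cdot(s*\sigma).$$

**LEMMA 2.2.1.** — *The filtration $\mathcal F_w$ is invariant under $\mathcal I$ and under the rescalings attached to all elements of $\mathfrak W$.*

*Proof.* The rescalings and $T$ preserve both factors of $M_w$ and commute with $*$. By 1.2 it remains to treat an element $\gamma$ of a root subgroup of $U$.

A function lies in $\mathcal F^i_w$ if and only if its value at $u\cdot(s*\sigma)$ is divisible by $s^i$. It therefore suffices to write $\gamma u\cdot(s*\sigma)$ in the same form near $s=0$.

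By (1), $\gamma u=u'\gamma'$ with $u'\in U_w$ and $\gamma'\in U\cap\dot wU\dot w^{-1}$. Conjugation by the rescaling has positive weights on $U_w$ and negative weights on $U\cap\dot wU\dot w^{-1}$. So $\gamma''=s^{-1}*\gamma'$ is polynomial in $s$ and congruent to $1$ modulo $s$. Near $s=0$ we can then write $\gamma''\sigma=u''\sigma''$ in $M_w$, and
$$\gamma u\cdot(s*\sigma)=u'\,(s*u'')\cdot(s*\sigma'').\qquad\square$$

**LEMMA 2.2.2.** — *Let $w<w'$. The projection $\Sigma_w\cap M_{w'}\to\Sigma_{w'}$ is smooth along $\Sigma_w\cap C_{w'}$. At such a point, the tangent space of $C_{w'}$ is the direct sum of $\mathrm{Lie}\,U_w$ and the tangent space of $\Sigma_w\cap C_{w'}$.*

*Proof.* The smooth scheme $C_{w'}$ is $U_w$-stable, so $C_{w'}\cap M_w=U_w\times(C_{w'}\cap\Sigma_w)$. This gives the second assertion.

It also shows that $M_w\cap M_{w'}\to U_w\times\Sigma_{w'}$, a morphism of smooth $\Sigma_{w'}$-schemes, is smooth on the fibres above the vertex. It is therefore smooth near these fibres. Now restrict it to $\{1\}\times\Sigma_{w'}$. $\square$

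**2.3.** — Starting from $M$, we perform one Rees construction for each $w\in\mathfrak W$, in increasing order, and call its parameter $s_w$.

Just before step $w$, the locus where all the earlier parameters are invertible is the product of $M^{\ge w}$ with a torus. Pull back $\mathcal F_w$ to this locus, and extend each of its ideals by schematic closure. Step $w$ is the Rees construction for this filtration.

Let $\widehat M$ be the final result. It carries an action of $\mathbb T=\mathbb G_m^{\mathfrak W}$ and, by Lemma 2.2.1, a commuting action of $\mathcal I$. Its boundary points are broken orbits, much as in Knutson's resolutions of Richardson varieties [Kn].

**PROPOSITION 2.3.1.** — *1) Consider a point of $\widehat M$ at which the vanishing parameters are $s_l=s_{w_l}$, with $w_1<\dots<w_k$ and $k\ge1$. Near this point, $\widehat M$ is the product of the torus of the other parameters with the scheme $Z$ of tuples*
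$$(u_l,\sigma_l,s_l)\in U_{w_l}\times\Sigma_{w_l}\times\mathbb A^1\qquad(1\le l\le k)$$
*such that $\sigma_{l-1}=u_l\cdot(s_l*\sigma_l)$ in $M$ for $l\ge2$. The map to $M$ is $u_1\cdot(s_1*\sigma_1)$, and $x(\sigma_k)$ is invertible.*

*2) One has $x=x'\prod_ws_w^\delta$ with $x'$ invertible. The map $((s_w),x'):\widehat M\to\mathbb A^{\mathfrak W}\times\mathbb G_m$ is smooth.*

*Proof.* We show by induction that after each step there are charts of this form, with two further properties: the map $Z\to\Sigma_{w_k}\times\mathbb A^k$ is smooth near the point, and $\sigma_k$ avoids the cells already treated. Over the locus where no parameter vanishes, the induction step is the description in 2.2.

Consider step $w$ on a chart $Z$. Where all the $s_l$ are invertible, the map $Z\to M$ differs from $\sigma_k$ by elements of $U$ and by rescalings. By Lemma 2.2.1, the filtration there is $\sigma_k^*\mathcal F_w$.

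If $\sigma_k\notin C_w$ at the given point, this filtration is trivial near it. Otherwise, Lemma 2.2.2 shows that $Z\to\Sigma_w\times\mathbb A^k$ is smooth near the point. The $s_l$ are then non-zero-divisors modulo each $\sigma_k^*\mathcal F_w^i$, so these ideals are the schematic closures. By flat base change, the Rees construction is
$$Z\times_{M_w}(U_w\times\Sigma_w^*\times\mathbb A^1).$$
This is the chart for $w_1<\dots<w_k<w$, and it has both required properties. Its points with $s_w\ne0$ lie over the complement of the centre, where the old charts apply.

At the end $\sigma_k$ avoids every cell, so $x(\sigma_k)$ is invertible. Part 2) follows, since $x=x(\sigma_k)\prod_l s_l^\delta$ and $\Sigma_{w_k}[1/x]$ is smooth over $W[x^{\pm1}]$. $\square$

**2.4.** — Choose $O$ of ramification index $\delta$, with uniformizer $\varpi$, and write $p=x_0\varpi^\delta$. Inside $\widehat M_O\times\mathbb G_m$, with coordinate $\rho$ on the last factor, impose
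$$x'=x_0\rho^\delta,\qquad\rho\prod_ws_w=\varpi .$$
This scheme lies over $M|_{x=p}$ and is strictly semi-stable by Proposition 2.3.1. Twisting it by the $\mathcal I$-torsor of 1.4 gives a scheme $X_0$ over $S_O$, étale locally isomorphic to it.

Let $X_1$ be the normalization of $X_0$ in the pull-back of $S_1$. In the charts of Proposition 2.3.1 we have equalities of matrices
$$\alpha=u_1\,(s_1*\sigma_1),\qquad\sigma_{l-1}=u_l\,(s_l*\sigma_l)\,b_l,\tag{4}$$
with $b_l$ upper triangular and invertible. The $a_j(\sigma_k)$ are units, and $\lambda_w-\nu_w=(p-1)\epsilon_w$. So (2) gives
$$y_j=(\text{unit})\prod_ls_l^{\epsilon_{w_l}(j)},\tag{5}$$
and $X_1\to X_0$ is étale. Thus $X_1$ is a strictly semi-stable torus model of $S_1$.

Consider the fractional monomials
$$\mu_{w,j}=\prod_{w'\ge w}s_{w'}^{\partial\lambda_{w'}(j)}\qquad(w\in\mathfrak W,\ 0\le j\le g).$$
Take the log blow-up of the fractional ideal generated by $1$ and the $\mu_{w,j}$, and apply (SS). We obtain a strictly semi-stable torus model $X_2$ of $S_1$ over an extension $O_2$ of $O$. It is log étale over $X_1\otimes O_2$.

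The open subset of $X_1$ where $s_w\ne0$ for all $w\neq\tau$ is a product $\mathbb T\times X^\circ$. Here $X^\circ$ is defined by $\rho=1$ and $s_w=1$ for $w\neq\tau$, so that $s_\tau=\varpi$. This open subset is smooth over $O$. Its base change is therefore also open in $X_2$.

**THEOREM 2.4.1.** — *Near each closed point of the special fibre of $X_2$ there are a relative logarithmic 1-form $\theta$, and a monomial $\eta$ in local equations of the components, such that*
$$d\log q\equiv\eta^p\,\theta\pmod p,\qquad p\in\varpi\,\eta^p\,\mathcal O_{X_2}.$$
*They have the following properties.*

*1) Outside $\mathbb T\times X^\circ$, the form $\theta$ does not vanish.*

*2) On $X^\circ$ one may take $\eta=\pi\varpi^{-m/p}$. The special fibre of $X^\circ$ maps to $S_\tau$. Above each point of $S_\tau$, the form $\theta$ has exactly $r_g$ zeros, all non-degenerate.*

## 3. — Proof of Theorem 2.4.1

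**3.1.** — We first compute $d\log q_j$ from the Kodaira–Spencer map. Let $R$ be a local ring without $p$-torsion, $A$ an abelian scheme over $R$, and $\xi$ a derivation of $R$. Let $\mathrm{KS}_\xi:\omega_{A^\vee}\to\mathrm{Lie}\,A$ be the map induced by the Gauss–Manin connection.

**LEMMA 3.1.1.** — *Let $P\in A[p](R)$ and $P^*\in A^\vee[p](R)$. Let $h\in\omega_{A^\vee}$ and $h^*\in\omega_A$ lift their Hodge–Tate images modulo $p$. Let $B$ be the extension of $A$ by $\mu_p$ defined by $P^*$, and let $q\in R^\times$ represent its fibre over $P$. Then $\mathrm{KS}_\xi(h)$ is divisible by $p$, and*
$$\xi(q)/q\equiv\pm\,h^*\big(p^{-1}\mathrm{KS}_\xi(h)\big)\pmod p.$$

*Proof.* For an $R$-algebra $R'$ put $A_\xi(R')=A(R'[\varepsilon])$, where $\varepsilon^2=0$ and $R$ maps to $R'[\varepsilon]$ by $r\mapsto r+\varepsilon\xi(r)$. This is an extension of $A$ by $\mathrm{Lie}\,A$, and its class is the Kodaira–Spencer class. The universal vector extension $E(A)$ therefore has a map $\iota:E(A)\to A_\xi$ over $A$, equal to $\pm\mathrm{KS}_\xi$ on $\omega_{A^\vee}$. The point $P$ gives a point $P_\xi\in A_\xi(R)$ killed by $p$.

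Suppose $pR'=0$. The fibre of $B$ over a point of $A_\xi(R')$ has a local Kummer class $q'(1+\varepsilon L)$, with $L\in R'$ well defined. This gives a homomorphism $L:A_\xi\to\mathbb G_a$ over $R/p$, and $L(P_\xi)=\xi(q)/q$.

On $\mathrm{Lie}\,A$, the map $L$ is $\pm h^*$. Indeed, let $f$ be a Kummer function for $B$ near the origin, with $f(0)=1$. Then $[p]^*f=f_1^p$, where $f_1$ restricts to the character $(P^*)^{\pm1}$ on $A[p]$. Differentiating at the origin and cancelling $p$ gives $d\log f=d\log f_1$ in $\omega_A$.

Thus $L\circ\iota$ is linear on $\omega_{A^\vee}$, and it splits the push-out of $E(A)$ by this linear form. By universality the linear form is zero. So $L\circ\iota$ factors through $A$, and hence vanishes.

Modulo $p$, the extension $E(A)$ is the push-out of $0\to A[p]\to A\to A\to0$ by the Hodge–Tate map [MM]. Hence $P$ has a lift $\tilde P\in E(A)(R)$ with $p\tilde P=\pm h$. The element $v=P_\xi-\iota(\tilde P)$ of $\mathrm{Lie}\,A$ satisfies $pv=\pm\mathrm{KS}_\xi(h)$, and $L(P_\xi)=L(v)=\pm h^*(v)$. $\square$

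**PROPOSITION 3.1.2.** — *Let $R$ be a strict local ring of $X_1$ or of $X^\circ$ above $o\in S(\mathbb F)$, and let $\xi$ be an $O$-derivation of $R$. Write $\varphi_j=\varphi_j(\alpha)$ and $\Gamma=\Gamma(\xi)$. Then*
$$\frac{\xi q_j}{q_j}\equiv\upsilon_j\,\pi^p\Big(\frac{y_{j+1}}{y_j}\Big)^p\Big(\xi\varphi_j+\Gamma_{j,j+1}+(\Gamma_{jj}-\Gamma_{j+1,j+1})\varphi_j\Big)\pmod p,$$
*where $\upsilon_j$ is a unit coming from the strict local ring of $S_{W[\zeta]}$ at $o$.*

*Proof.* We omit units of this kind. Apply Lemma 3.1.1 to $A=A_j$, $P=P_{j+1}$ and $P^*=P_{1-j}$.

The module $\omega_{G_{j+1}^\vee}=\mathrm{coker}(\omega_j\to\omega_{j+1})$ is generated by $\alpha e_{j+1}$. It maps to $\omega_j/p$ through the isogeny $A_{j+1}\to A_{j+n}=A_j$. By 1.4 we may take
$$h=y_{j+1}\,t\,\alpha e_{j+1}.$$

The matrix $\beta$ embeds $\mathrm{Lie}\,A_i$ as a direct summand of $V_i$. So $\omega_{G_j}=\mathrm{coker}(\omega_{A_j}\to\omega_{A_{j-1}})$ is generated by $\beta$ followed by the $e_{j-n}$-coordinate of $V_{j-1}$. Pulling back along $A_j=A_{j-n}\to A_{j-1}$, we may take
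$$h^*(v)=y_{1-j}\cdot(\text{the }e_j\text{-coordinate of }\beta v\in V_j).$$

Put $H=\beta(\xi\alpha+\Gamma\alpha)$. The $e_j$-coordinate of $tHe_{j+1}$ is congruent to $pH_{j,j+1}$ modulo $p^2$. Hence
$$\xi q_j/q_j\equiv y_{j+1}\,y_{1-j}\,H_{j,j+1}\pmod p.$$
The entry $H_{j,j+1}$ depends only on the diagonal blocks with indices $j,j+1$. On these blocks,
$$\alpha=\begin{pmatrix}1&\varphi_j\\0&1\end{pmatrix}\begin{pmatrix}a_j&0\\0&a_{j+1}\end{pmatrix},\qquad\beta=-p\,\alpha^{-1}.$$
So $H_{j,j+1}$ is $-p\,a_{j+1}/a_j$ times the last bracket in the statement. Now use (2). $\square$

**3.2.** — Take a closed point of the special fibre of $X_2$. Let $w_1<\dots<w_k$ be the chain attached to its image in $X_1$. Write
$$\mu_{l,j}=\prod_{i\ge l}s_i^{\partial\lambda_{w_i}(j)},\qquad \mu_{k+1,j}=1,\qquad u_{l,j}=(u_l)_{j,j+1}.$$
These monomials generate the fractional ideal of 2.4 near the point.

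The functions $\varphi_j$ transform by the rules
$$\varphi_j(u\alpha)=\varphi_j(\alpha)+u_{j,j+1},\qquad\varphi_j(s*\alpha)=s^{-\partial\lambda(j)}\varphi_j(\alpha),\qquad \varphi_j(\alpha b)\in\varphi_j(\alpha)+\frac{a_j(\alpha)}{a_{j+1}(\alpha)}R .$$
Applying them to (4) gives
$$\mu_{1,j}\,\varphi_j(\alpha)=\sum_{l=1}^k\mu_{l,j}\,u_{l,j}+(\text{regular function}).$$
Indeed, $\varphi_j(\sigma_k)$ is regular. The term contributed by $b_l$ is a multiple of $\prod_{i\ge l}s_i^{\nu_{w_i}(j+1)-\nu_{w_i}(j)}$, which is regular because the $\nu_w$ are increasing.

By (5), $(y_{j+1}/y_j)^p$ is a unit times $\varpi^{-m}\mu_{1,j}$. The weights were chosen so that the factor $\varpi^{-m}$ is the same for every $j$. Since the exponents in the $\mu_{l,j}$ are divisible by $p$, and $\Gamma$ vanishes at $o$, Proposition 3.1.2 gives
$$d\log q\equiv\pi^p\varpi^{-m}\Big(\sum_{j=0}^g\sum_{l=1}^k\upsilon'_j\,\mu_{l,j}\,(du_{l,j}+\theta_{l,j})+\theta_0\Big)\pmod p.\tag{6}$$
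Here the $\upsilon_j'$ are units, $\theta_0$ is a regular logarithmic form, and the $\theta_{l,j}$ are logarithmic forms vanishing at the point.

On $X_2$, one of the monomials $\mu_{l,j}$ with $1\le l\le k+1$ divides all the others. Call it $\mu$, and put
$$\eta=\pi\varpi^{-m/p}\mu^{1/p}.$$
By (3), $\partial\lambda_w(j)\ge m-p\delta/(p-1)$. Also $m<p\delta/(p-1)$. So $\eta$ is regular. The quotient $p/\eta^p$ is a unit times $\varpi^{m-\delta/(p-1)}\mu^{-1}$, hence is divisible by $\varpi$. Dividing (6) by $\eta^p$ defines $\theta$.

**3.3.** — We prove part 1). Outside $\mathbb T\times X^\circ$ we have $w_k\ne\tau$, so $w_k$ has a descent $j\in[0,g]$. Then $\mu_{k,j}$ is a negative power of $s_k$. Hence $\mu^{-1}$ vanishes at the point, and $\theta_0$ does not contribute to the value of $\theta$.

Call $(l,j)$ *dominant* if $\mu_{l,j}/\mu$ is a unit. The value of $\theta$ at the point is a combination, with non-zero coefficients, of the $du_{l,j}$ for the dominant pairs.

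If $(l,j)$ is dominant, then $j$ is a descent of $w_l$. Otherwise $\mu_{l,j}/\mu_{l+1,j}$ would vanish at the point. Comparing with $\mu_{l-1,j}$ shows in the same way that $j$ is an ascent of $w_{l-1}$ when $l\ge2$.

The locus $s_1=\dots=s_k=0$ in the chart $Z$ is the product
$$U_{w_1}\times\prod_{l=2}^k(\Sigma_{w_{l-1}}\cap C_{w_l})\times\Sigma_{w_k},$$
and $u_l$ is a function on the $l$-th factor. Fix a dominant pair $(l,j)$. The $j$-th simple root vector of $U$ gives a tangent vector $\xi$ to $C_{w_l}$. By (1), for each descent $j'\in[0,g]$ of $w_l$,
$$du_{l,j'}(\xi)=\begin{cases}1&j'=j,\\0&j'\ne j.\end{cases}$$

If $l\ge2$, Lemma 2.2.2 allows us to correct $\xi$ by an element of $\mathrm{Lie}\,U_{w_{l-1}}$ so that it becomes tangent to the $l$-th factor. This element has zero $(j',j'+1)$-entry at each ascent $j'$ of $w_{l-1}$. So the correction does not change $du_{l,j'}(\xi)$ for any dominant pair $(l,j')$.

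The vector $\xi$ kills the $ds_w$ and $dx'$. It therefore defines a relative logarithmic tangent vector to $X_1$, and hence to $X_2$. Exactly one of the dominant terms is non-zero on $\xi$. Thus $\theta(\xi)\ne0$.

**3.4.** — We turn to part 2). Let $\Sigma$ be the fibre of $\Sigma_\tau\otimes\mathbb F$ at $x=x_0$, where we keep the name $x_0$ for the residue class. It is an open subset of the Lagrangian Grassmannian. The next lemma is a version in characteristic $p$ of the description of critical points due to Peterson and Rietsch ([Ri], [LT]).

**LEMMA 3.4.1.** — *For $\gamma_0,\dots,\gamma_g\in\mathbb F^\times$, the function $\Phi=\sum_{j=0}^g\gamma_j\varphi_j$ has exactly $2^g$ critical points on $\Sigma$, all non-degenerate.*

*Proof.* We determine the critical scheme. Let $\sigma$ be a point of $\Sigma$ with values in an Artin local $\mathbb F$-algebra $R$. Let $\omega\subset R^n$ be the image of $\sigma$ at $t=x_0$, a Lagrangian.

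To a tangent vector $\dot\sigma$ attach $X=\dot\sigma\sigma^{-1}$, a rational function of $t$ with values in $\mathfrak{sp}_n$. Its expansion at $t=0$ is upper triangular, and its expansion at $t=\infty$ is strictly lower triangular. It has at most a simple pole at $x_0$, with residue in
$$\mathfrak u=\{Y\in\mathfrak{sp}_n:Y\omega=0\}.$$
If the residue vanishes, then $X$ is constant, hence zero. Both modules have rank $d$, so the residue identifies the tangent space with $\mathfrak u$.

Let $F$ be the periodic matrix in the symplectic Lie algebra, supported on the first subdiagonal, that represents $Y\mapsto\sum\gamma_jY_{j,j+1}$ under the trace pairing. All its subdiagonal entries are non-zero. Let $\varphi$ be the matrix with the $\varphi_j(\sigma)$ on the first superdiagonal, and put $h=[\varphi,F]$.

Write $X=X_0+X_1+\cdots$ by diagonals at $t=0$. Then $\dot\varphi=X_1+[X_0,\varphi]$. The form $\mathrm{tr}((F+h)X)\,dt/t$ is regular at infinity, so
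$$d\Phi(\dot\sigma)=\mathrm{Res}_{0}\,\mathrm{tr}\big((F+h)X\big)\frac{dt}t=-x_0^{-1}\,\mathrm{tr}\big((F(x_0)+h)\,\mathrm{Res}_{x_0}X\big).$$
Thus $\sigma$ is critical if and only if $F(x_0)+h$ preserves $\omega$.

In that case $\sigma^{-1}(F+h)\sigma$ has no pole at $x_0$, so it is a Laurent polynomial. Its diagonal part, computed at $0$, is $h+[F,\varphi]=0$. Computed at $\infty$, it is $\dot\tau^{-1}h\dot\tau$. Hence $h=0$. Conversely, if $F(x_0)$ preserves $\omega$, the same comparison for $\sigma^{-1}F\sigma$ gives $h=0$. The critical scheme is therefore the scheme of $F(x_0)$-stable Lagrangians lying in $\Sigma$.

The characteristic polynomial of $F(x_0)$ is $T^n-c$ with $c\neq0$, and $p\nmid n$. So the stable Lagrangians form a reduced scheme with $2^g$ points. Each $e_i$ is a cyclic vector for $F(x_0)$, so $e_i,\dots,e_{i+g-1}$ form a basis modulo any stable Lagrangian. Hence all $2^g$ points lie in $\Sigma$. $\square$

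On $X^\circ$ we have $\alpha=\varpi*\sigma$ with $\sigma\in\Sigma_\tau$, and $\mu=1$. So its special fibre maps to $S_\tau$. Divide the $y_j$ by $\varpi^{\epsilon_\tau(j)}$, whose exponent is independent of $j$. The fibre above $o\in S_\tau$ is then
$$\{(\sigma,y_1,\dots,y_g):\ \sigma\in\Sigma,\ \ y_j^{p-1}=\kappa_j\,a_j(\sigma)\},\qquad\kappa_j\in\mathbb F^\times .$$
On this fibre $\Gamma$ vanishes and the $\upsilon_j$ are constant. By Proposition 3.1.2, $\theta$ is a combination of the $(y_{j+1}/y_j)^p\,d\varphi_j(\sigma)$, for $0\le j\le g$, with non-zero constant coefficients.

Let $D\in T$ have entries $D_j=y_j$ for $1\le j\le g$. By (2), $y_j/D_j$ is constant for every $j$. Write $\sigma=D^p\cdot\sigma'$. Then
$$\varphi_j(\sigma)=(D_j/D_{j+1})^p\varphi_j(\sigma'),\qquad a_j(\sigma)=(D_j/D_{j-g})^p\,a_j(\sigma').$$
Since $p$-th powers have zero differential, $\theta=d\Phi(\sigma')$ for a function $\Phi$ as in Lemma 3.4.1. The equations of the fibre become
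$$(D_j\,D_{g+1-j}^{\,p})^{-1}=\kappa_j\,a_j(\sigma')\qquad(1\le j\le g).$$
So $\sigma'$ makes the fibre a finite étale cover of $\Sigma$, of degree $(p+1)^{\lceil g/2\rceil}(p-1)^{\lfloor g/2\rfloor}$. Lemma 3.4.1 now gives part 2), and Theorem 2.4.1 is proved. $\square$

## 4. — Application: construction of a semi-stable model of $S_\chi$

From now on $O$ denotes the current base ring, initially $O_2$, and $\varpi$ denotes its uniformizer.

**4.1.** — Let
$$R=O[[t_1,\dots,t_k,z_1,\dots,z_l]]/(t_1\cdots t_k-\varpi)$$
be a complete local ring of $X_2$. Put $R'=R\otimes_OO[\varpi^{1/p}]$.

**LEMMA 4.1.1.** — *In $R'$ one has $q=f^p(1+\eta^pv)$, with $f$ a unit and $dv\equiv(1+\eta^pv)\,\theta\pmod\varpi$.*

*Proof.* The ring $R/p$ is the quotient of $\mathbb F[[t,z]]$ by a power of $t_1\cdots t_k$. Expand $q$ in monomials.

A monomial killed by all the $t_i\partial_{t_i}-t_{i'}\partial_{t_{i'}}$ and all the $\partial_{z_i}$ is a power of $\varpi$ times a $p$-th power. The terms of this kind therefore add up to $f^p$ in $R'/p$, for some unit $f$. Every other term is divisible by $\eta^p$, by Theorem 2.4.1, and so is $p$. This gives $v$. Take logarithmic differentials and divide by $\eta^p$ to obtain the congruence. $\square$

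Extend $O$ by $\varpi^{1/p}$, and let $Y_0$ be the normalization of the base change of $X_2$ in the pull-back of $S_\chi$. Writing $q^{1/p}=f(1+\eta y)$, we get
$$y^p+\sum_{0<i<p}\binom pi\eta^{i-p}y^i=v.\tag{7}$$
The middle coefficients lie in the maximal ideal.

Suppose $\theta$ does not vanish at the point. Then $v$, minus a constant, can replace one of the coordinates $z_i$. Equation (7) defines a local ring of the same form as $R'$, with $y$ in place of $v$. This ring is normal, so it is the complete local ring of $Y_0$. Hence $Y_0$ has a single point above the given one, and it is log smooth there.

**4.2.** — The remaining points form finitely many free $\mathbb T$-orbits, so we can work over $X^\circ$. There $v$ has a non-degenerate critical point modulo $\varpi$. By the Morse lemma, $v=c+\sum_{i=1}^dz_i^2$ in suitable formal coordinates.

Enlarge $O$ so that $1+\eta^pc$ is a $p$-th power, absorb it into $f^p$, and rescale the $z_i$. We may then assume $c=0$. The hypersurface (7) has smooth generic fibre and reduced special fibre. It is therefore normal, and describes $Y_0$.

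Let $a$ be the valuation of $\pi/\eta$, a positive even integer. Give $\varpi$, $y$ and the $z_i$ the weights $1$, $a$ and $pa/2$, and perform the Rees construction. The ideals involved are primary to the closed point, hence algebraic. Put
$$\varpi=s\varpi',\qquad y=s^aY,\qquad z_i=s^{pa/2}Z_i .$$
The coefficient $p\eta^{1-p}$ has valuation $(p-1)a$. The terms of (7) with $1<i<p$ have weight greater than $pa$. So modulo $s$ the equation is
$$Y^p-c'\varpi'^{\,a(p-1)}Y=\sum Z_i^2,\qquad c'\in\mathbb F^\times .$$
Its derivatives in $Y$ and the $Z_i$ vanish together only at $\varpi'=Y=Z_i=0$, which has been removed. Along $s=0$, the new scheme is therefore smooth over $\mathrm{Spec}\,O[s,\varpi']/(s\varpi'-\varpi)$.

Doing this at every zero of $\theta$ gives a *log smooth torus model $Y_1$ of $S_\chi$*. Where $s=0$ and $\varpi'\ne0$, it is smooth and the torus acts freely. After rescaling, the quotient of this locus consists of one copy of $Y^p-Y=\sum Z_i^2$ for each zero of $\theta$.

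**4.3.** — It remains to remove the torus. We use the torific ideals of Abramovich and de Jong ([AdJ], [AT]).

**LEMMA 4.3.1.** — *Let $Y$ be a log smooth torus model. After a finite extension of $O$, there is a strictly semi-stable scheme, projective over $Y/\mathbb T$, which is isomorphic to it wherever $Y$ is smooth and $\mathbb T$ acts freely.*

*Proof.* By (SS) we may assume that $Y$ is strictly semi-stable. For a character $\kappa$ of $\mathbb T$, let $J_\kappa$ be the ideal generated, locally over $Y/\mathbb T$, by the functions of weight $\kappa$. It is the unit ideal where the action is free.

Choose finitely many $\kappa$ whose restrictions exhaust the characters of every stabilizer. Let $Y'$ be the normalized blow-up of the product of these $J_\kappa$. By (SS) it suffices to show that $Y'/\mathbb T$ is log smooth.

Take a closed point of the special fibre, with stabilizer $H$. Lifting characters from its orbit gives, near that orbit, an equivariant map to $\mathbb T/H$. This map is an isomorphism on the orbit. So its fibre through the point is strictly semi-stable there, and $Y/\mathbb T$ is locally the quotient of this fibre by $H$.

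Choose $H$-homogeneous coordinates $t_i,z_j$ on the fibre, with $\prod t_i=\varpi$. The ideal $J_\kappa$ is generated by the monomials of weight $\kappa|_H$. One of them involves only the $t_i$, since $J_\kappa$ is trivial on the generic fibre.

Thus $Y'/\mathbb T$ is étale locally the fibre $\prod t_i=\varpi$ of a toric scheme. The characters of its torus are the $H$-invariant Laurent monomials, among which $\prod t_i$ is primitive. Its fan is the subdivision of the orthant by the functions $\mathrm{ord}\,J_\kappa$. The fibre is log smooth for the full toric boundary, and we must discard the horizontal divisors. These correspond to the rays $f_j$ dual to the $z_j$, because the face that they span is not subdivided.

Let $C$ be a cone of the fan containing $f_j$, and let $\kappa$ restrict to the weight of $z_j$. On the chart of $C$, the ideal $J_\kappa$ is generated by a monomial $b$ of that weight. It does not involve $z_j$, since $\mathrm{ord}_{f_j}J_\kappa=0$. The invariant character $\ell=z_j/b$ is non-negative on $C$ and takes the value $1$ on $f_j$.

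Suppose that $\ell(v)>0$ for another extremal ray $v$ of $C$. No monomial that computes any $\mathrm{ord}_vJ_{\kappa'}$ can involve $z_j$, since replacing $z_j$ by $b$ would lower its order. So the points $v\pm\varepsilon f_j$, for small $\varepsilon$, lie in the orthant and have the same minimizing monomials as $v$. This is impossible for a ray of the fan.

Hence $\ell$ vanishes on all the other rays. The chart of $C$ is therefore the product of the affine line with coordinate $\ell$ and the chart of a face. The function $\prod t_i$ comes from the second factor. Splitting off every $f_j$ in this way leaves only vertical boundary divisors. $\square$

**4.4.** — Let $\ell\ne p$ be a prime, and let $\psi$ be a non-trivial character of the Galois group $\mu_p$ of $S_\chi\to S_1$. Let $\mathcal L_\psi$ be the $\psi$-part of the direct image of $\overline{\mathbb Q}_\ell$ from $S_\chi$ to the generic fibre of $S$.

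**THEOREM 4.4.1.** — *Suppose $p>2g+1$.*

*1) Over a finite extension $O$ of $W$, there is a strictly semi-stable scheme, projective over $S_O$, with generic fibre $S_\chi$. Above each point of $S_\tau$, its special fibre has $r_g$ disjoint open subsets isomorphic to $Y^p-Y=\sum_{i=1}^dZ_i^2$.*

*2) The complex of nearby cycles $R\Psi(\mathcal L_\psi)$ on $S_{\mathbb F}$ is supported on $S_\tau$. Its stalk at each point of $S_\tau$ is concentrated in degree $d$ and has dimension $r_g$.*

*Proof.* Part 1) follows by applying Lemma 4.3.1 to $Y_1$.

For part 2), note that $\mu_p$ acts on $Y_1$, because $y\mapsto\zeta y+\pi/\eta$ preserves the filtration of 4.2. Apply proper base change to the quotient stack of $Y_1$ by its torus, which is tame and proper over $S_O$.

Outside the Artin–Schreier varieties, $\mu_p$ fixes the points of the special fibre. Near such a point, $Y_1$ is smooth over a toric $O$-scheme by a $\mu_p$-invariant map. So $\mu_p$ acts trivially on the nearby cycles there, and this closed subset contributes nothing to the $\psi$-part.

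Along the Artin–Schreier varieties, $Y_1$ is smooth. Each of them therefore contributes the $\psi$-part of its cohomology with compact support. By the Künneth formula, this is the $d$-th tensor power of the $\psi$-part for the curve $Y^p-Y=Z^2$. It is one-dimensional and lies in degree $d$. $\square$

*Remarks.* 1) For $g=1$ one has $r_1=2(p+1)$. Multiplying by the supersingular mass $(p-1)/24$ gives $(p^2-1)/12$. This is minus the Euler characteristic of $\Gamma_1(p)$, as it should be.

2) Lemma 4.3.1 also applies to $X_0$ and $X_1$. For $p>2g+1$, the construction therefore gives semi-stable models at the levels $\Gamma_0(p)$ and $I_1$ in every genus, after a finite extension.

3) The weights of 2.2 and the proof of Lemma 3.4.1 make sense for $\mathrm{GL}_n$ and the Grassmannian of $r$-planes, with $\binom nr$ critical points. This suggests the same theorem for unitary Shimura varieties of any signature at split primes $p>n+1$. That case has not been written out here.
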